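\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\shO}{\mathcal{O}}
\newcommand{\shC}{\mathcal{C}}
\newcommand{\shD}{\mathcal{D}}
\newcommand{\shP}{\mathcal{P}}
\newcommand{\shR}{\mathcal{R}}
\newcommand{\shU}{\mathcal{U}}
\newcommand{\shEnd}{\mathcal{E}nd}
\newcommand{\shHom}{\mathcal{H}om}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Sym}{\operatorname{Sym}}
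\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\gr}{\operatorname{gr}}

\begin{document}

\title{Strong semistability and the fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a semistable sheaf on a smooth complex projective variety. We attach to $E$ a unitary flat bundle and show that, modulo almost every prime, $E$ is strongly semistable if and only if this flat bundle is. On a simply connected variety it follows that almost all reductions of every semistable sheaf are strongly semistable, and that almost all reductions of a stable sheaf remain stable on every finite cover. There is no condition on the rank or on the holonomy group. We deduce degree bounds for tight closure from stability in characteristic zero.
\end{abstract}

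\maketitle

\section*{Introduction}

This paper identifies the obstruction which prevents semistability in characteristic zero from implying strong semistability modulo large primes. It is always a unitary representation of the fundamental group.

Our motivation comes from tight closure. Let $R$ be a normal standard graded domain and let $f_1,\ldots,f_n$ be homogeneous $R_+$-primary elements of degrees $d_i$. Brenner \cite{brennerproj} translated the tight closure of $I=(f_1,\ldots,f_n)$ into the geometry of the relation bundle $\shR$ on $\Proj R$, partly in order to argue independently of the characteristic. He singled out
$$\nu=\frac{d_1+\ldots+d_n}{n-1}$$
as the critical degree in dimension two. If $\shR$ is \emph{strongly semistable}, which means that all its Frobenius pull-backs are semistable, then indeed $R_{\geq\nu}\subseteq I^*$ \cite{brennerslope}, and $R_{\geq t\nu}\subseteq I^*$ in dimension $t+1$ \cite{brennerlinear}.

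Semistability passes from characteristic zero to almost all reductions. Strong semistability consists of infinitely many conditions and is much harder to control. Miyaoka \cite[Problem 5.4]{miyaoka} asked whether a semistable bundle on a curve has at least a dense set of strongly semistable reductions. Brenner \cite{brennermiyaoka} found bundles on Fermat curves for which infinitely many reductions are not strongly semistable. This phenomenon makes tight closure depend on the prime \cite{brennerkatzman}, and its analogue in geometric families underlies the counterexample to localization \cite{brennermonsky}.

In higher dimension Shepherd-Barron \cite[Theorem 5, Corollary 6]{shepherdbarron} proved that a semistable bundle of rank two with a dense set of Frobenius unstable reductions is projectively unitary flat. In particular there is no such bundle on a simply connected variety. Langer \cite[Conjecture 6.1]{langermixed} proposed an extension to higher rank. Recently \cite{langerreduction} he established the flatness conclusion for stable sheaves $E$ which have rank at most three or for which $\Sym^2E$ is stable, and he deduced the statement on simply connected varieties under the same hypotheses. He also showed that the flatness conclusion is false in ranks four and six. These are the strongest earlier results known to us. They leave open what happens for a general sheaf, even on a simply connected surface.

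We treat all semistable sheaves on smooth projective varieties. For a polystable sheaf $E$ let $\shU(E)$ be the largest unitary flat direct summand of $\shEnd E$. For a semistable sheaf we use the associated polystable one. Our main result is the following (Theorem \ref{main}).

\smallskip
\emph{For almost all reductions $s$, the sheaf $E_s$ is strongly semistable if and only if $\shU(E)_s$ is strongly semistable.}
\smallskip

If the fundamental group is finite, or more generally virtually solvable, then almost all reductions of every semistable sheaf are therefore strongly semistable (Corollary \ref{fundamental}). This answers Miyaoka's question for such varieties in a strong form. The bound on the prime is uniform for sheaves with a fixed Hilbert polynomial, including those which do not lift to characteristic zero (Corollary \ref{uniform}). On an arbitrary variety we find that Shepherd-Barron's theorem holds for stable sheaves of every prime rank (Corollary \ref{primerank}), and that the tangent bundle of a canonically polarized manifold has strongly semistable reduction almost everywhere (Corollary \ref{tangent}).

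There is a companion result for stability. Almost all reductions of a stable sheaf $E$ remain stable on every finite cover, separable or not, if and only if $\shU(E)=\shO$ (Theorem \ref{covers}). On a simply connected variety this condition is automatic.

We outline the method. As in \cite{shepherdbarron} and \cite{langerreduction}, a destabilizing subsheaf gives an invertible subsheaf $M$ of the Frobenius pull-back $F^{e*}W$ of an exterior power $W$. The use of holonomy groups in this problem is also taken from \cite{langerreduction}. That paper proceeds through the pseudoeffectivity of line bundles on associated homogeneous bundles. We differentiate $M$ instead. By a Wronskian argument, differential operators of order $O(p^{e-1})$ already move $M$ to a subsheaf which generically descends to $W$. This order is negligible against $p^e$. If $W$ is stable, then $F^{e*}W$ is thus built from line bundles close to $M$ and from torsion sheaves on a divisor of small degree. A computation of Chern characters bounds the discriminant of $W$ by $O(1/p)$, so it vanishes.

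Wronskians in positive characteristic are classical, see \cite{garciavoloch}. Differential operators were applied to degree bounds for tight closure by Smith \cite{smith}. Our estimate can be seen as a quantitative Frobenius analogue of flatness criteria for pseudoeffective sheaves such as the one in \cite{horingpeternell}.

We do not solve Miyaoka's problem on curves of genus at least two. There $\shU(E)=\shEnd E$ for every polystable $E$, and the main theorem says nothing. We also do not consider singular varieties, for which there are results in \cite{langerreduction}.

Section \ref{reductions} fixes the setting. Section \ref{operators} contains the estimate in positive characteristic, and section \ref{invertible} applies it to reductions. Section \ref{holonomy} provides the necessary group theory. The main theorems are proved in sections \ref{strong} and \ref{finite}. In section \ref{tight} we return to tight closure.

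\section{Reductions and unitary summands}
\label{reductions}

Throughout, $Y$ is a smooth connected projective variety of dimension $t\geq2$ over an algebraically closed field, with a polarization $H$. Multiplying $H$ does not affect stability, so we take it very ample. We put $h=H^t$. For divisors we write $\deg D=DH^{t-1}$ and $D\cdot D'=DD'H^{t-2}$. Likewise $\ch_2(V)$ stands for the number $\ch_2(V)H^{t-2}$.

A torsion free sheaf $V$ of rank $r$ has slope $\mu(V)=\deg c_1(V)/r$ and \emph{discriminant}
$$\Delta(V)=c_1(V)^2-2r\ch_2(V)\in\ZZ\,.$$
The discriminant does not change under twisting by a line bundle. Stability always means slope stability, and it depends only on the reflexive hull. A \emph{polystable} sheaf is a direct sum of stable reflexive sheaves of equal slope. Tensor operations on reflexive sheaves are always followed by the reflexive hull.

In characteristic $p$ we denote the absolute Frobenius morphism by $F$. It is flat, and $F^{e*}$ multiplies $\ch_i$ by $q^i$, where $q=p^e$. We use the following facts without further comment.

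\begin{enumerate}
\item Duals, tensor products and exterior powers of strongly semistable sheaves are strongly semistable (\cite[Theorem 3.23]{ramanan}, \cite[Theorem 6.1]{langerpositive}). It follows that $V$ is strongly semistable if and only if $\shEnd V$ is.
\item A sheaf with a filtration whose quotients are torsion free of equal slope is strongly semistable if and only if all quotients are.
\item Strong semistability can be tested after a finite \'etale cover, by Galois descent of the Harder--Narasimhan filtration.
\end{enumerate}

Now let the ground field be $\CC$. We call a vector bundle \emph{unitary} if it is associated to a unitary representation of $\pi_1(Y)$. Such a bundle is polystable of degree zero. Homomorphisms between unitary bundles are parallel, so direct summands of unitary bundles are unitary. We call $W$ \emph{projectively unitary} if $\shEnd W$ is unitary. We need the theorem of Donaldson and Uhlenbeck--Yau in the version for reflexive sheaves.

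\begin{theorem}[{\cite[Theorem 3, Corollary 3]{bandosiu}}]
\label{duy}
A reflexive sheaf $W$ on $Y$ is polystable if and only if it has an admissible Hermite--Einstein metric. In particular tensor products and exterior powers of polystable sheaves are polystable. For polystable $W$ we have $\Delta(W)\geq0$. In the case of equality $W$ is locally free and the metric is projectively flat, so $W$ is projectively unitary.
\end{theorem}

For a semistable sheaf $E$ let $\gr E$ be the direct sum of the reflexive hulls of its Jordan--H\"older factors. It is well defined up to isomorphism \cite[Section 1.6]{huybrechtslehn}.

\begin{definition}
The \emph{unitary part} of a polystable sheaf of degree zero is the sum of its unitary stable summands. For a semistable sheaf $E$ we denote by $\shU(E)$ the unitary part of $\shEnd(\gr E)$.
\end{definition}

The variety $Y$ and any finite collection of sheaves, maps and covers have a model over $S=\Spec A$, where $A\subset\CC$ is a finitely generated $\ZZ$-algebra. A \emph{reduction} $s$ is a point of $S$ with values in an algebraically closed field of positive characteristic. We write $Y_s$, $E_s$ for the fibers. A statement holds for \emph{almost all} $s$ if it holds for all reductions in a dense open subset of $S$. By Chevalley's theorem this is unaffected by enlarging $A$.

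For almost all $s$ the characteristic exceeds any given bound. Smoothness, reflexivity, exact sequences, global generation, ampleness, intersection numbers and the vanishing of $\Hom$ groups pass to almost all reductions. So do stability and semistability (\cite{maruyama}, \cite[Section 2.3]{huybrechtslehn}). We shall only apply these principles to finitely many objects at a time.

\section{Differential operators and the discriminant}
\label{operators}

In this section the ground field $k$ has characteristic $p>0$. Fix an integer $a\geq0$ such that $T_Y(aH)$ is globally generated, and put $c=t(a+1)$.

Let $\shD^j$ be the sheaf of differential operators of order $\leq j$ on $\shO_Y$, in the sense of Grothendieck. We have $\shD^j/\shD^{j-1}=(\Sym^j\Omega_Y)^\vee$. Since $\Omega_Y(-aH)$ is a subbundle of a trivial bundle, so is its $j$-th symmetric power. Therefore
\begin{equation}
\label{generated}
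(\shD^j/\shD^{j-1})(ajH)\ \text{ is globally generated.}
\end{equation}
An operator $P$ of order less than $q=p^e$ is linear over $q$-th powers. Hence it acts on every sheaf $F^{e*}V$ by $P(f\otimes v)=P(f)\otimes v$.

\begin{lemma}
\label{wronskian}
Let $K=k(Y)$, let $V_K$ be a $K$-vector space of dimension $r\leq p$, let $e\geq1$ and let $0\neq v\in F^{e*}V_K$. Put $l=p^{e-1}$. Then $\shD_K^{(r-1)l}v=F^{e*}V'_K$ for a subspace $V'_K\subseteq V_K$.
\end{lemma}

\begin{proof}
Consider the chain of nonzero $K$-subspaces $B_j=\shD_K^{jl}v$ for $0\leq j\leq r-1$. They are defined because $(r-1)l<q$. If the chain is strictly increasing, then $B_{r-1}$ is the whole space.

Otherwise $B_j=B_{j+1}$ for some $j$, and then $\shD_K^lB_j\subseteq B_j$. Choose a separating transcendence basis of $K$. The algebra $\End_{K^q}(K)$ is generated by $K$ and the divided power operators $\partial_i^{(p^b)}$ with $b<e$, and these lie in $\shD_K^l$. So $B_j$ is stable under $\End_{K^q}(K)$, and in particular $B_j=B_{r-1}$. Now $\End_{K^q}(K)$ is a full matrix algebra over $K^q$ with simple module $K$. Hence its submodules in $F^{e*}V_K$ are exactly the subspaces $F^{e*}V'_K$.
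\end{proof}

\begin{lemma}
\label{intersection}
\leavevmode
\begin{enumerate}
\item For every divisor $D$ we have $D^2\leq(\deg D)^2$.
\item For effective divisors $D,D'$ we have $D\cdot D'\geq-c\deg D\deg D'$.
\item Let $Z\subsetneq Y$ be a closed subscheme with divisorial part $D$, and let $L$ be invertible. Then $c_1(\shO_Z\otimes L)=D$ and $\ch_2(\shO_Z\otimes L)\geq L\cdot D-D^2/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) follows from the Hodge index theorem, since $h\geq1$.

(ii) Distinct prime divisors meet non-negatively. So it is enough to show $D^2\geq-c\deg D$ for a prime divisor $D$. Cut with $t-2$ general members of $|H|$. We obtain a smooth surface $X$ on which $D$ induces a reduced curve. The divisor $taH-K_Y$ is nef. Thus adjunction gives for each component $C$ of this curve
$$C^2\geq-2-K_X\cdot C\geq-2-(ta+t-2)\deg C\geq-c\deg C\,.$$
Summing over the components yields the claim.

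(iii) The kernel of $\shO_Z\otimes L\to\shO_D\otimes L$ is supported in codimension at least two, so its $\ch_2$ is non-negative. Moreover $\ch(\shO_D\otimes L)=(1-e^{-D})e^{L}$.
\end{proof}

The following proposition is the key step. The constants in it do not depend on $e$.

\begin{proposition}
\label{hull}
Let $V$ be torsion free of rank $r\leq p$. Let $M$ be invertible and let $\sigma:M\to F^{e*}V$ be nonzero, where $e\geq1$. Put $q=p^e$ and $\theta=a(r-1)h/p$. Then there is a saturated subsheaf $V'\subseteq V$, say of rank $\rho$, such that $\sigma(M)\subseteq F^{e*}V'$ and the following hold.
\begin{enumerate}
\item $\mu(V')\geq\dfrac{\deg M}{q}-\theta$.
\item Let $w\geq0$ be an integer such that $V'(wH)$ is globally generated and $\rho wH-c_1(V')$ is nef. Let $\epsilon\geq0$ satisfy $\deg M\geq q(\mu(V')-\epsilon)$, and put $\eta=\epsilon+\theta$. Then
$$\Delta(V')\leq\rho^2\eta\,\bigl(4w+(2c+\rho+3)\eta\bigr)\,.$$
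\end{enumerate}
\end{proposition}

\begin{proof}
Let $B$ be the image of
$$\shD^{(r-1)p^{e-1}}\otimes_{\shO_Y}M\longrightarrow F^{e*}V\,,\qquad P\otimes x\longmapsto P(\sigma(x))\,.$$
The tensor product is formed with the right module structure, and the map is linear for the left one. By \ref{wronskian} the generic fiber of $B$ is that of $F^{e*}V'$ for a unique saturated subsheaf $V'\subseteq V$. As $F$ is flat, $F^{e*}V'$ is saturated. Hence $\sigma(M)\subseteq B\subseteq F^{e*}V'$, and $F^{e*}V'/B$ is a torsion sheaf.

Put $\beta=a(r-1)p^{e-1}=\theta q/h$. Filter $B$ by the order of the operators and refine this filtration using \eqref{generated}. We obtain a finite filtration in which each factor is a quotient of a sheaf $M(-b_jH)$ with $0\leq b_j\leq\beta$. Exactly $\rho$ factors are equal to $M(-b_jH)$. Let $b\leq\rho\beta$ be the sum of the corresponding numbers $b_j$. The other factors have the form $\shO_{Z_j}\otimes M(-b_jH)$ with $Z_j\subsetneq Y$. Let $D''$ be the sum of the divisorial parts of these $Z_j$. Let $D'$ be the effective divisor of the torsion sheaf $F^{e*}V'/B$, and put $D=D'+D''$. Then
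\begin{equation}
\label{firstchern}
q\,c_1(V')=\rho M-bH+D\,.
\end{equation}
Taking degrees proves (i).

For (ii) put $\delta=\deg D$. By \eqref{firstchern} and the definition of $\eta$,
\begin{equation}
\label{small}
0\leq\delta\leq\rho\eta q\,,\qquad 0\leq bh\leq\rho\eta q\,,\qquad\beta\leq\eta q\,.
\end{equation}
The sheaf $F^{e*}V'$ is a quotient of a direct sum of copies of $\shO_Y(-wqH)$. So we can continue the filtration of $B$ to a filtration of $F^{e*}V'$ with additional factors $\shO_{Z_j}(-wqH)$. Their divisorial parts add up to $D'$.

We compute the Chern character of $Q=F^{e*}V'\otimes M^{-1}$ from this filtration. The invertible factors contribute $b_j^2h/2\geq0$ to $\ch_2(Q)$. The divisorial parts $D_j$ of all the $Z_j$ satisfy $\sum D_j^2\leq\sum(\deg D_j)^2\leq\delta^2$. Thus \ref{intersection}(iii) gives
$$\ch_2(Q)\geq-\beta\deg D''-wq\deg D'-M\cdot D'-\delta^2/2\,.$$
By \eqref{firstchern}, the nefness assumption and \ref{intersection}(ii),
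$$\rho\,M\cdot D'=q\,c_1(V')\cdot D'+b\deg D'-D\cdot D'\leq\rho(wq+\beta)\deg D'+c\delta^2\,.$$
Together these yield
$$\ch_2(Q)\geq-(2wq+\beta)\delta-\Bigl(\frac c\rho+\frac12\Bigr)\delta^2\,.$$
Finally $c_1(Q)=D-bH$, so $c_1(Q)^2\leq(\delta-bh)^2\leq(\rho\eta q)^2$. Therefore
$$q^2\Delta(V')=\Delta(Q)\leq(\rho\eta q)^2+2\rho(2wq+\beta)\delta+(2c+\rho)\delta^2\,.$$
Inserting \eqref{small} and dividing by $q^2$ proves (ii).
\end{proof}

\section{Invertible subsheaves of Frobenius pull-backs}
\label{invertible}

From now on $Y$ is defined over $\CC$. We show that an invertible subsheaf of almost maximal degree only involves projectively unitary summands.

\begin{proposition}
\label{gap}
Let $W=\bigoplus_jW_j$ be polystable of slope $\mu$, with stable summands $W_j$. There is $\epsilon>0$ such that the following holds for almost all $s$ and all $e\geq1$. Let $M$ be invertible on $Y_s$ with $\deg M\geq p^e(\mu-\epsilon)$, and let $\sigma:M\to F^{e*}W_s$ be nonzero. Let $J$ be the set of indices at which $\sigma$ has a nonzero component. Then $W_J=\bigoplus_{j\in J}W_j$ is projectively unitary.
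\end{proposition}

\begin{proof}
Let $r$ and $r_j$ be the ranks of $W$ and $W_j$. Choose $a$ as in section \ref{operators}. Choose $w\geq0$ such that all $W_j(wH)$ are globally generated and all $r_jwH-c_1(W_j)$ are ample. These choices remain valid for almost all $s$. We may also assume that the $W_{j,s}$ are stable and reflexive, and that $\Hom(W_{i,s},W_{j,s})=0$ unless $W_i\cong W_j$. Choose $\eta_0>0$ with
\begin{equation}
\label{etazero}
\eta_0<1/r^2\quad\text{and}\quad r^2\eta_0\bigl(4w+(2c+r+3)\eta_0\bigr)<1\,.
\end{equation}
Put $\epsilon=\eta_0/2$. For almost all $s$ we have $p\geq r$ and $\theta\leq\eta_0/2$.

Let $V'\subseteq W_s$ be the subsheaf given by \ref{hull}. Then $\mu-\eta_0\leq\mu(V')\leq\mu$. Both slopes have denominator at most $r$, so $\mu(V')=\mu$. Moreover $V'$ is reflexive, since it is saturated in $W_s$.

Let $J'$ be a minimal set of indices such that the projection $V'\to W_{J',s}$ is injective. For $j\in J'$ the kernel of $V'\to W_{J'\setminus\{j\},s}$ is nonzero, has slope at least $\mu$ and embeds into $W_{j,s}$. By stability it has rank $r_j$. Hence $V'$ and $W_{J',s}$ have the same rank and the same degree. So the projection is an isomorphism in codimension one, and by reflexivity it is an isomorphism.

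Now \ref{hull}(ii) applies and gives $\Delta(W_{J'})=\Delta(V')<1$. The discriminant is an integer, so $W_{J'}$ is projectively unitary by \ref{duy}.

For $j\in J$ the projection $V'\to W_{j,s}$ is nonzero, because $\sigma(M)\subseteq F^{e*}V'$. Therefore $W_j\cong W_i$ for some $i\in J'$. Thus $\shEnd W_J$ is a sum of direct summands of $\shEnd W_{J'}$, and it is unitary.
\end{proof}

\section{Holonomy}
\label{holonomy}

Let $E$ be polystable of rank $r$ and put $\shU=\shU(E)$. We relate the projectively unitary summands of the exterior powers of $E$ to $\shU$. For this we use a projective version of the holonomy group of \cite{balajikollar}.

Let $Y^0$ be the locus where $E$ is locally free, and fix $y\in Y^0(\CC)$. Let $\shC$ be the category of direct summands of finite sums of tensor powers of $\shEnd E$. Its objects are polystable of degree zero by \ref{duy}, and they are locally free on $Y^0$. A nonzero map between stable reflexive sheaves of equal slope is an isomorphism. Hence $\shC$ is a semisimple Tannakian category, with fiber functor $V\mapsto V_y$; see \cite{delignemilne} for this formalism. Its group $G$ is reductive. It acts faithfully on $\End(E_y)$ and respects the multiplication, so $G\subseteq\PGL(E_y)$.

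The unitary objects of $\shC$ are closed under sums, tensor products, duals and summands. Thus they are the representations of a quotient $\Gamma=G/N$, and the unitary part of an object $V$ has fiber $V_y^N$. In particular
$$\shU_y=\End(E_y)^N\,.$$
Since homomorphisms of unitary bundles are parallel, monodromy defines a homomorphism $\pi_1(Y,y)\to\Gamma$ with Zariski dense image. The preimage $\tilde N\subseteq\GL(E_y)$ of $N$ is reductive, and $\shU_y$ is its commutant.

If $W$ is a direct summand of $\bigwedge^iE$, then $\shEnd W$ is a direct summand of $\shEnd(E^{\otimes i})=(\shEnd E)^{\otimes i}$. So it belongs to $\shC$.

\begin{lemma}
\label{adjoint}
Let $U$ be a unitary object of $\shC$. For almost all $s$, if $\shU_s$ is strongly semistable, then so is $U_s$.
\end{lemma}

\begin{proof}
The $G$-module $\Lie\Gamma$ is a quotient of $\Lie G$, which is a submodule of $\End(E_y)$. Since $G$ is reductive and $N$ acts trivially on $\Lie\Gamma$, this module is a direct summand of $\shU_y$.

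Let $\pi:Y'\to Y$ be the finite \'etale cover corresponding to the preimage of the identity component $\Gamma^0$ in $\pi_1(Y,y)$. Decomposing $U_y$ into irreducible $\Gamma^0$-modules gives a decomposition $\pi^*U=\bigoplus U_i$ into flat bundles. The center of $\Gamma^0$ acts on $U_{i,y}$ by scalars, so $\End(U_{i,y})$ is a representation of the adjoint group of $\Gamma^0$. For this group $\Lie\Gamma$ is a faithful self-dual representation. Hence $\shEnd U_i$ is a direct summand of a sum of tensor powers of $\pi^*\shU$.

These finitely many splittings persist for almost all $s$. If $\shU_s$ is strongly semistable, then so are its pull-back to $Y'_s$, the bundles $\shEnd U_{i,s}$, and therefore the $U_{i,s}$. They all have degree zero. So $\pi^*U_s$ and $U_s$ are strongly semistable.
\end{proof}

\begin{lemma}
\label{decomposable}
Suppose that $\shU=\shO_Y$. Let $0<i<r$ and let $W$ be a projectively unitary direct summand of $\bigwedge^iE$. Then for every $y\in Y^0(\CC)$ the fiber $W_y$ contains no nonzero decomposable vector.
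\end{lemma}

\begin{proof}
The reductive group $\tilde N$ has scalar commutant, so it acts irreducibly on $E_y$. Since $\shEnd W$ is unitary, $\tilde N$ commutes with the subspace $\End(W_y)$ of $\End(E_y^{\otimes i})$. Hence it preserves $W_y$ and acts on it by scalars. A nonzero decomposable vector in $W_y$ would define an $\tilde N$-invariant subspace of $E_y$ of dimension $i$.
\end{proof}

\section{Strong semistability}
\label{strong}

\begin{theorem}
\label{main}
Let $E$ be a semistable torsion free sheaf on a smooth polarized complex projective variety $Y$. Then for almost all $s$ the following are equivalent.
\begin{enumerate}
\item $E_s$ is strongly semistable.
\item $\shU(E)_s$ is strongly semistable.
\end{enumerate}
\end{theorem}

\begin{proof}
By spreading out a Jordan--H\"older filtration we may replace $E$ by $\gr E$. Then $\shU(E)$ is a direct summand of $\shEnd E$, and (i) implies (ii).

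For $0<i<r$ decompose $\bigwedge^iE$ into stable sheaves. Let $U$ be the direct sum of the bundles $\shEnd W$, where $W$ runs through the projectively unitary ones among these summands, for all $i$. This is a unitary object of $\shC$. Let $s$ be such that \ref{gap} holds for every $\bigwedge^iE$ and \ref{adjoint} holds for $U$.

Suppose that (i) fails. Then for some $e\geq1$ there is a subsheaf of $F^{e*}E_s$ of rank $0<i<r$ and slope greater than $p^e\mu(E)$. Its determinant $M$ is invertible of degree greater than $p^e\mu(\bigwedge^iE)$. We get a nonzero map $M\to F^{e*}(\bigwedge^iE)_s$, first outside codimension two and then everywhere by reflexivity. By \ref{gap} it has a nonzero component $M\to F^{e*}W_s$, where $W$ is one of the projectively unitary summands. Hence $W_s$ is not strongly semistable, and neither are $\shEnd W_s$ and $U_s$. By \ref{adjoint} statement (ii) fails.
\end{proof}

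\begin{corollary}
\label{fundamental}
Suppose that every finite-dimensional unitary representation of $\pi_1(Y)$ has virtually abelian image. This holds if $\pi_1(Y)$ is finite or virtually solvable. Then almost all reductions of every semistable torsion free sheaf on $Y$ are strongly semistable.
\end{corollary}

\begin{proof}
On a finite \'etale cover $\shU(E)$ becomes a direct sum of line bundles of degree zero. Such a sum is strongly semistable in every characteristic. For the second sentence, note that the identity component of a virtually solvable compact Lie group is a torus.
\end{proof}

Without any hypothesis on $\pi_1(Y)$, the same argument applies if $E$ is polystable and the algebra $\shU(E)_y$ is commutative. This algebra is then a product of copies of $\CC$, on which the monodromy acts by permuting the factors. So $\shU(E)$ is trivial on a finite \'etale cover. We give two instances.

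\begin{corollary}
\label{primerank}
Let $E$ be a stable reflexive sheaf of prime rank which is not projectively unitary. Then almost all reductions of $E$ are strongly semistable.
\end{corollary}

\begin{proof}
Since $E$ is simple, the preimage of $G$ in $\GL(E_y)$ acts irreducibly. By Clifford's theorem all irreducible $\tilde N$-modules in $E_y$ have the same dimension and the same multiplicity $l$. So $l$ divides the rank. If $l$ equals the rank, then $N$ is trivial and $\shEnd E$ is unitary. Hence $l=1$, and $\shU(E)_y$ is commutative.
\end{proof}

\begin{corollary}
\label{tangent}
Suppose that $K_Y$ is ample. Then almost all reductions of $T_Y$ are strongly semistable with respect to $K_Y$.
\end{corollary}

\begin{proof}
The K\"ahler--Einstein metric of Aubin and Yau is a Hermite--Einstein metric on $T_Y$. The summand $\shU(T_Y)$ of $\shEnd T_Y$ is parallel. The induced Hermite--Einstein connection on it is flat, since its Chern classes vanish. So $\shU(T_Y)_y$ commutes with the restricted Riemannian holonomy group.

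The de Rham decomposition of the universal cover has no flat factor, because the Ricci curvature is negative. Thus the restricted holonomy group is a product of nontrivial groups, each acting irreducibly on one summand of $T_{Y,y}$ and trivially on the others. Its commutant is therefore commutative.
\end{proof}

\begin{remark}
The counterexamples of rank four and six in \cite{langerreduction} are tensor products. One factor is the pull-back $B$ of Brenner's rank two bundle on the Fermat quintic \cite{brennermiyaoka}, and the other factor is not projectively flat. There $\shU(E)$ contains $\shEnd B$, which accounts for the unstable reductions. These examples also show that \ref{primerank} needs a condition on the rank and that \ref{fundamental} needs a condition on $\pi_1(Y)$. We do not know whether the condition in \ref{fundamental} is necessary.
\end{remark}

\section{Stability on finite covers}
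\label{finite}

We call a sheaf $V$ on $Y_s$ \emph{universally stable} if for every finite surjective morphism $f:Y'\to Y_s$ from a normal variety the reflexive hull of $f^*V$ is stable with respect to $f^*H$. This includes stability of all Frobenius pull-backs.

\begin{theorem}
\label{covers}
For a stable torsion free sheaf $E$ on $Y$ the following are equivalent.
\begin{enumerate}
\item $\shU(E)=\shO_Y$.
\item $E_s$ is universally stable for almost all $s$.
\item The closed points $s$ for which $E_s$ is universally stable are dense in $S$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $E$ is reflexive.

(i) $\Rightarrow$ (ii). We show first that all $F^{e*}E_s$ are stable. Fix decompositions of the $\bigwedge^iE$, $0<i<r$, into stable sheaves. For each projectively unitary partial sum $W_J$ consider the scheme of $i$-planes in the fibers of $E$ over $Y^0$ whose Pl\"ucker vector lies in $W_J$. It is empty by \ref{decomposable}. Hence its reduction is empty for almost all $s$.

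Suppose that $F^{e*}E_s$, $e\geq1$, has a subsheaf of rank $0<i<r$ and slope at least $p^e\mu(E)$. By \ref{gap} its determinant maps into $F^{e*}W_{J,s}$ for one of these $W_J$. This yields a point of the above scheme with values in $k(Y_s)^{1/q}$, a contradiction.

Now let $f:Y'\to Y_s$ be a finite cover on which $E_s$ is not stable. It stays non-stable on every further cover. So we may assume that $f=F^e\circ g$, where $g$ is Galois. The sheaf $V=F^{e*}E_s$ is stable. The reflexive hull of $g^*V$ is polystable: its maximal destabilizing subsheaf and its socle are Galois invariant, so outside codimension two they descend to subsheaves of $V$. As this hull is not stable, it has a non-scalar endomorphism.

Write $\shEnd E=\shO_Y\oplus W$, where $W$ is the trace free part. We have found a nonzero section of $f^*W_s$ over $f^{-1}(Y_s^0)$. Its Frobenius pull-backs are nonzero sections of $F^{e'*}W_s\otimes f_*\shO_{Y'}$ over $Y_s^0$, for all $e'$. Embed $f_*\shO_{Y'}$ into a sum of copies of $\shO(bH)$ with $b\geq0$. By reflexivity we get nonzero maps
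$$M=\shO(-bH)\longrightarrow F^{e'*}W_s\,,$$
with $b$ independent of $e'$. Add a nonzero map $M\to\shO=F^{e'*}\shO$, and apply \ref{gap} to $\shEnd E$ for large $e'$. It shows that $\shO_Y\oplus W_j$ is projectively unitary for some stable summand $W_j$ of $W$. Then $W_j=\shHom(\shO_Y,W_j)$ is unitary, contrary to (i).

(ii) $\Rightarrow$ (iii) is clear.

(iii) $\Rightarrow$ (i). Choose a closed point $s$ as in (iii) at which $U=\shU(E)_s$ is a locally free direct summand of $\shEnd E_s$ with numerically trivial Chern classes. The bundles $F^{e*}U$ are semistable, have the same Hilbert polynomial and are defined over one finite field. By boundedness \cite[Section 4]{langerpositive} two of them are isomorphic. By the theorem of Lange and Stuhler \cite[Satz 1.4]{langestuhler}, a bundle isomorphic to one of its iterated Frobenius pull-backs becomes trivial on a finite \'etale cover. So $f^*U$ is trivial for some finite cover $f$. The reflexive hull of $f^*E_s$ is stable and hence simple. Therefore $U$ has rank one.
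\end{proof}

\begin{corollary}
\label{simply}
If $\pi_1(Y)$ has no nontrivial finite quotient, then almost all reductions of every stable torsion free sheaf on $Y$ are universally stable.
\end{corollary}

\begin{proof}
Finitely generated linear groups are residually finite, so all unitary bundles on $Y$ are trivial. Stable sheaves are simple, and hence $\shU(E)=\shO_Y$.
\end{proof}

Our reductions were not required to be closed points, and the base ring was arbitrary. This gives uniform statements in positive characteristic.

\begin{corollary}
\label{uniform}
Let $S$ be of finite type over $\ZZ$, let $\mathcal Y\to S$ be a smooth polarized projective family with geometrically connected fibers, and fix a polynomial $P$. Suppose that all complex fibers satisfy the hypothesis of \ref{fundamental}. Then there is $p_0$ such that on every geometric fiber of characteristic $p>p_0$ every semistable torsion free sheaf with Hilbert polynomial $P$ is strongly semistable. If the complex fibers satisfy the hypothesis of \ref{simply}, then $p_0$ can be chosen such that the stable ones are universally stable.
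\end{corollary}

\begin{proof}
The semistable sheaves in question form a bounded family over $S$ \cite[Section 4]{langerpositive}. So they are the geometric fibers of a flat family over an open subscheme $T$ of a Quot scheme, and $T$ is of finite type over $\ZZ$. Let $Z\subseteq T$ be the closure of the set of points of positive characteristic at which strong semistability fails.

Suppose that a component of $Z$ dominates $\Spec\ZZ$. A nonempty affine open subset of it is then the base of a model of a semistable sheaf on a complex fiber. The bad points are dense in this base, which contradicts \ref{fundamental}. Thus $Z$ lies over finitely many primes. For the second statement use the open set of stable sheaves and \ref{simply}.
\end{proof}

\section{Degree bounds for tight closure}
\label{tight}

Let $R$ be a normal standard graded domain over an algebraically closed field such that $Y=\Proj R$ is smooth of dimension $t\geq2$. Let $f_1,\ldots,f_n$ be homogeneous $R_+$-primary elements of degrees $d_i\geq1$. Put $I=(f_1,\ldots,f_n)$ and $\nu=(\sum d_i)/(n-1)$. The relation bundle is defined by
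$$0\longrightarrow\shR\longrightarrow\shP=\bigoplus_i\shO_Y(-d_i)\longrightarrow\shO_Y\longrightarrow0\,,$$
and $\mu(\shR(m))=(m-\nu)h$. In characteristic $p$ an element $f$ lies in $I^*$ if $uf^q\in I^{[q]}$ for some $u\neq0$ and all large $q$.

The following inclusion bound is due to Brenner \cite{brennerlinear}. We give the short proof, since we do not assume $R$ to be Cohen--Macaulay.

\begin{lemma}
\label{inclusion}
In characteristic $p$, if $\shR$ is strongly semistable, then $R_{\geq t\nu}\subseteq I^*$.
\end{lemma}

\begin{proof}
Write $H^j_*$ for the sum of the cohomology groups of all twists. By normality $R/I^{[q]}$ embeds into $H^1_*(F^{e*}\shR)$. The modules $H^j_*(\shO_Y)$ with $0<j<t$ have finite length, so they are killed by some homogeneous $u_0\neq0$. Pull back the sequences
$$\textstyle0\longrightarrow\bigwedge^{j+1}\shR\longrightarrow\bigwedge^{j+1}\shP\longrightarrow\bigwedge^j\shR\longrightarrow0\,.$$
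For $0<j<t$ we see that $u_0$ kills the kernel of the connecting map
$$\textstyle H^j_*(F^{e*}\bigwedge^j\shR)\longrightarrow H^{j+1}_*(F^{e*}\bigwedge^{j+1}\shR)\,.$$

Let $f\in R_m$ with $m\geq t\nu$, and let $u\neq0$ be homogeneous of degree $b$ with $bh>\deg K_Y$. The bundle $(F^{e*}\bigwedge^t\shR)(mq+b)$ is semistable of slope at least $bh$. Its top cohomology vanishes by Serre duality. Hence $u_0^{t-1}uf^q\in I^{[q]}$ for all $q$.
\end{proof}

\begin{theorem}
\label{bounds}
Let $R$ and $I$ be defined over $\CC$.
\begin{enumerate}
\item Suppose that $\shR$ is semistable and that $Y$ satisfies the hypothesis of \ref{fundamental}. Then $(R_s)_{\geq t\nu}\subseteq I_s^*$ for almost all $s$.
\item Suppose that $\shR$ is stable. Then for almost all $s$ we have $(I_s^*)_m=(I_s)_m$ for all $m\leq\nu$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) follows from \ref{fundamental} and \ref{inclusion}.

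(ii) We note first that $\Delta(\shR)>0$ if $\nu$ is an integer. Otherwise $\shR(\nu)$, which has $c_1=0$, would be unitary by \ref{duy}. The Nakano vanishing theorem would give $H^1(Y,\shR)=0$, since $t\geq2$. But $1\in H^0(Y,\shO_Y)$ maps to a nonzero class in this group.

Fix $0\leq m\leq\nu$. Choose $w\geq0$ such that $\shR(m+w)$ is globally generated and has no first cohomology. Choose $\eta_0$ as in \eqref{etazero} with $r=n$. For almost all $s$ these properties and the stability of $\shR$ persist, the ring $R_s$ is normal, $p\geq n$ and $\theta\leq\eta_0/2$.

Let $f_0\in(I_s^*)_m$. The relations of total degree $m$ between $f_0,f_1,\ldots,f_n$ form a bundle $V$, which sits in the forcing sequence of \cite[Section 3]{brennerproj},
$$0\longrightarrow\shR_s(m)\longrightarrow V\longrightarrow\shO\longrightarrow0\,.$$
If this sequence splits, then $f_0\in I_s$. The bundle $V(w)$ is globally generated.

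There is a homogeneous $u\neq0$, say of degree $b$, with $uf_0^q\in I_s^{[q]}$ for all large $q$. This gives maps $\shO(-b)\to F^{e*}V$ whose composition with the projection to $\shO$ is $u$. Take $q$ so large that $bh/q\leq\eta_0/2$, and let $V'\subseteq V$ be given by \ref{hull}. Then $\mu(V')\geq-\eta_0>-1/n$, so $\deg V'\geq0$. Moreover $V'\to\shO$ is nonzero. Hence $V''=V'\cap\shR_s(m)$ has degree $\geq0$.

If $V''=0$, then $V'$ is invertible of degree $\geq0$ and maps isomorphically onto $\shO$. So the sequence splits, as required.

If $V''\neq0$, then stability forces $m=\nu$ and $V'=V$. In this case $c_1(V)=0$, and \ref{hull}(ii) gives $\Delta(V)<1$. This is impossible, because the integer $\Delta(V)$ equals $\frac n{n-1}\Delta(\shR)>0$.
\end{proof}

\begin{remark}
The point of \ref{bounds} is that the degrees $t\nu$ and $\nu$ themselves are included. For $t=1$ these two degrees coincide, and tight closure in this degree can depend on the prime. For instance, in $K[x,y,z]/(x^7+y^7-z^7)$ the relation bundle of $(x^4,y^4,z^4)$ is semistable in characteristic zero. The element $x^3y^3$, of degree $\nu=6$, lies in the tight closure for $p\equiv3$ and not for $p\equiv2$ modulo $7$ \cite{brennerkatzman}.

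Smooth complete intersections of dimension at least two are simply connected. For their homogeneous coordinate rings \ref{uniform} therefore shows that semistability suffices in \ref{inclusion} as soon as $p>p_0$. Here $p_0$ depends only on $t$, on the degrees of the defining equations and on $d_1,\ldots,d_n$.
\end{remark}

\end{document}
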